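\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bc}{\mathbb C}
\newcommand{\bd}{\mathbb D}
\newcommand{\bh}{\mathbb H}
\newcommand{\br}{\mathbb R}
\newcommand{\bz}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bv}{\mathbf v}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\title[Basmajian's Identity and Rigidity for Tame Manifolds]{Basmajian's Identity and Quasiconformal Rigidity Fail for Tame Hyperbolic Manifolds in Dimension Four and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the normal flow from the compact totally geodesic boundary of a hyperbolic $n$-manifold that equals its convex core. If $n\le 3$ and the fundamental group is finitely generated, the flow returns to the boundary almost surely, which is Basmajian's identity. We show that for every $n\ge4$ the return probability can be arbitrarily small, even when the manifold is topologically tame and its boundary is prescribed. The same construction shows that Sullivan's rigidity theorem fails for every $n\geq 4$: for some closed surface $S$, the product $S\times\br^{n-2}$ has two complete hyperbolic metrics with full limit set whose holonomies are quasiconformally conjugate but not conjugate. Both results come from a method for eliminating a component of the conformal boundary by adjoining a surface group.
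\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete hyperbolic $n$-manifold with compact, non-empty, totally geodesic boundary. Its \emph{orthospectrum} $|O_M|$ lists, with multiplicity, the lengths of the oriented geodesic arcs perpendicular to $\partial M$ at both ends. For $x\in\partial M$ let $L(x)\in(0,\infty]$ be the time at which the normal geodesic from $x$ returns to $\partial M$. We regard $L$ as a random variable for the normalized volume on $\partial M$ and write $A_k(M)$ for its $k^{th}$ moment. The set where $L$ is finite is a disjoint union of balls, one for each orthogeodesic (see \cite{basmajian,calegari}), and so
\begin{equation}\label{eq:spots}
V(\{L<\infty\})=\sum_{\ell\in|O_M|}V_{n-1}\Big(\log\coth\frac\ell2\Big),
\end{equation}
where $V_{n-1}(r)$ is the volume of a ball of radius $r$ in $\bh^{n-1}$.

For compact $M$, Vlamis \cite{vlamis} proved that every $A_k(M)$ is finite and is a sum over the orthospectrum. His starting point is that $L$ is finite almost everywhere. To ask whether this survives without compactness, one should assume that $M$ equals its convex core, so that geodesics cannot leave through a funnel. The natural topological substitute for compactness is that $M$ be \emph{tame}, that is, a compact manifold with a closed subset of its boundary removed. These hypotheses suffice for $n\le 3$. We show that they suffice in no other dimension.

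\begin{Thm}\label{basfail}
Let $n\ge4$, let $\Sigma$ be a closed connected orientable hyperbolic $(n-1)$-manifold, and let $\varepsilon>0$. There is a tame complete hyperbolic $n$-manifold $M$, equal to its convex core and with totally geodesic boundary $\Sigma$, such that
$$\sum_{\ell\in|O_M|}V_{n-1}\Big(\log\coth\frac\ell2\Big)\le\varepsilon\,V(\partial M).$$
Thus $L=\infty$ with probability at least $1-\varepsilon$, and for $\varepsilon<1$ all positive moments of $L$ are infinite.
\end{Thm}

\begin{Thm}\label{flex}
Let $n\ge4$ and $H>1$. There are a closed orientable surface $S$ and two complete hyperbolic metrics on $S\times\br^{n-2}$ such that both limit sets are the whole sphere, the identity map has dilatation at most $H$, and the two holonomy representations are not conjugate in $\Isom(\bh^n)$.
\end{Thm}

\noindent
These should be compared with the following two results.

\begin{Thm}[Basmajian's Identity, \cite{basmajian}]
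If $M$ is compact, then the sum in \eqref{eq:spots} equals $V(\partial M)$.
\end{Thm}

\begin{Thm}[Sullivan, \cite{sullivan}]\label{sullivan}
Let $\Gamma<\Isom^+(\bh^3)$ be a finitely generated Kleinian group. A quasiconformal homeomorphism of the sphere that conjugates $\Gamma$ to a Kleinian group and is conformal on the domain of discontinuity is a M\"obius transformation.
\end{Thm}

Theorems \ref{basfail} and \ref{flex} are special cases of one statement. Let $\Delta$ be a convex cocompact Kleinian group, possibly trivial, and let $\ol N_\Delta$ be the compact manifold $(\bh^n\cup\Omega_\Delta)/\Delta$. Fix a component $\mathcal C$ of its boundary, with a smooth probability measure. Write $\Omega_\Delta=\Omega_0\sqcup\Omega_1$, where $\Omega_0$ is the preimage of $\mathcal C$.

\begin{Thm}\label{main}
For $n\ge4$ and $H>1$ there is a closed orientable surface $S$ with the following property. Given $\Delta$, $\mathcal C$ and $\varepsilon>0$, let $N$ be the interior of the boundary connected sum of $\ol N_\Delta$ and $S\times D^{n-2}$, formed along $\mathcal C$. Then $N$ has two complete hyperbolic metrics whose holonomies $\rho,\rho'$ restrict to the inclusion on $\Delta$ and which satisfy the following, with $\Gamma=\rho(\pi_1N)$.
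\begin{enumerate}
\item $\Omega_\Gamma=\Gamma\Omega_1$.
\item The subset $(\Omega_0\cap\Omega_\Gamma)/\Delta$ of $\mathcal C$ has measure at most $\varepsilon$.
\item The identity of $N$ has dilatation at most $H$, and the quasiconformal conjugacy it induces on the sphere is conformal on $\Omega_\Gamma$.
\item $\rho$ and $\rho'$ are not conjugate in $\Isom(\bh^n)$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{ahlfors}
For every $n\ge 4$ there is a tame hyperbolic $n$-manifold whose limit set has positive measure and is the complement of a dense union of disjoint round open balls.
\end{Cor}

The motivation is the role of tameness in dimension three. There Canary \cite{canary} proved that the limit set of a tame manifold is either null or the whole sphere, and Agol \cite{agoltame} and Calegari--Gabai \cite{cg} proved that finite generation implies tameness. This is why Basmajian's identity extends to finitely generated groups when $n=3$. In higher dimensions Kapovich and Potyagailo \cite{kp} showed that the finiteness theorems of Ahlfors and Sullivan fail; see also \cite{bm}. Kapovich \cite{kapovich} suggests that a good structure theory may require groups of finite type. Our results show that the measure and rigidity theorems are not restored even by tameness. A different failure for surface groups, that of Cannon--Thurston maps, was recently found by Dular \cite{dular}. Non-rigid ball packings with residual set of positive measure, without a finitely generated group, appear in \cite{bkm}.

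The idea of assembling higher-dimensional groups from geometrically infinite three-dimensional ones is due to Kapovich and Potyagailo. We glue the cusps of a three-dimensional punctured sphere group in pairs, so that the limit set contains an infinite necklace of tangent $2$-spheres. Each joint of the necklace is one of finitely many gluing maps, and the order in which they occur can be prescribed by the geometry of the $3$-manifold (\S3 and \S4). A finite supply of joints is enough to steer the necklace along any arc (\S5). In \S6 we steer it densely through the conformal boundary, including the boundary created by the necklace itself, and we do so in two hyperbolic structures at once. The groups obtained contain parabolic elements, and we do not estimate the genus of $S$.

\section{Kleinian Groups}

Put $G=\Isom^+(\bh^n)$. A \emph{Kleinian group} is a discrete torsion-free subgroup $\Gamma<G$. We write $\Lambda_\Gamma$ for its limit set and $\Omega_\Gamma$ for the complement of $\Lambda_\Gamma$ in the sphere at infinity. The \emph{convex core} is the quotient by $\Gamma$ of the convex hull of $\Lambda_\Gamma$. We use the upper half-space model with height coordinate $t$, write $\ol\bh^n$ for its compactification, and write $T_v$ for translation by $v\in\br^{n-1}$.

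A \emph{bordered manifold} $\ol Q$ is a manifold with boundary modelled on $(G,\ol\bh^n)$. Its interior $Q$ is hyperbolic, and its double has a conformal structure. A map of bordered manifolds is \emph{even} if it extends to a smooth map of the doubles commuting with the reflections. All our maps and isotopies will be even; cutoff and extension arguments are carried out symmetrically on the doubles. The \emph{dilatation} of a diffeomorphism $f$ is $\sup\|df\|\,\|df^{-1}\|$. A diffeomorphism of $\bh^n$ with finite dilatation extends to a homeomorphism of $\ol\bh^n$ that is quasiconformal on the sphere.

We will use two standard deformation theorems.

\begin{Thm}[Hyperbolic Dehn filling, \cite{thurston,bp}]\label{dehn}
Fill some cusps of an orientable finite-volume hyperbolic $3$-manifold along slopes tending to infinity, leaving the others complete. Eventually the fillings are hyperbolic, and their metrics can be arranged to converge smoothly on compact subsets of the original manifold. Their thick parts stay in a fixed compact subset, and their holonomies converge.
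\end{Thm}

\begin{Thm}[Holonomy principle, \cite{thurston,ceg}]\label{holonomy}
Let $\ol Q$ be a bordered manifold with universal cover $\wt Q$, let $C\subset \ol Q$ be compact, and let $C'$ be a compact neighborhood of $C$. Let $\rho_\nu\to\rho$ be representations of $\pi_1Q$ in $G$, and let $D\colon\wt Q\to\ol\bh^n$ be an even $\rho$-equivariant map. Suppose that off the preimage of $C$ we are given even $\rho_\nu$-equivariant maps $E_\nu\to D$. Then there are even $\rho_\nu$-equivariant maps $D_\nu\to D$ on $\wt Q$, for large $\nu$, that equal $E_\nu$ off the preimage of $C'$. Convergence is smooth on compact sets.
\end{Thm}

\noindent
This relative form has the usual proof. Equivariant maps are sections of flat bundles. Over $C'$ these bundles can be identified so that the flat connections converge, and one then interpolates between the sections $D$ and $E_\nu$.

\section{A Family of Three-Manifolds}

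\subsection{Blocks}

Fix $m\ge2$ and let $S_0$ be a sphere with $4m$ punctures $A_a,B_a,A_a',B_a'$, for $1\le a\le m$. We call $A_a$ and $B_a$ \emph{special}. A pants decomposition of $S_0$ has a dual trivalent tree whose leaves are the punctures, and an elementary move \emph{flips} an interior edge of this tree.

We recall a construction of Agol \cite{agol}. Color the faces of the regular ideal octahedron as a checkerboard and double it along the white faces. The resulting \emph{block} is bounded by four totally geodesic thrice-punctured spheres. It models one flip: the equatorial vertices correspond to the four adjacent edges of the tree, and the poles to the old and the new edge.

Take an infinite sequence of flips in which every interior edge is eventually flipped, and stack the corresponding blocks. The pants present after a given number of flips form a \emph{level}. Attach Fuchsian funnels below the first level. The result is a complete hyperbolic manifold, diffeomorphic to $S_0\times\br$ with a locally finite sequence of horizontal simple closed curves removed. Each removed curve gives a torus cusp. Filling it along a slope $1/\nu$ amounts to regluing the product by a power of a Dehn twist.

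Each flip adjacent to a leaf $X$ adds a ring of two unit squares to a horospherical section of the cusp $X$. So $X$ has a \emph{chart}: positively oriented coordinates $(z,r)\in\bc\times(0,\infty)$ on $\bh^3$ in which the cusp is at infinity and its group is generated by $z\mapsto z+2$. The octahedra stand over the unit squares of $\bz[i]$, the levels stand over horizontal lines, and $\operatorname{Im}z$ increases with the level. The horoballs $\{r\ge1\}$ develop to Ford spheres of $\bz[i]$. Hence two of them are tangent if they are joined by an edge of an octahedron, and are at distance at least $\log2$ otherwise. The edges of the octahedra are the seams of the pants.

\subsection{Prescribing the contacts}

Choose a base tree in which each special leaf $X$ shares a vertex with $X'$. Call the third edge at that vertex the \emph{stem} of $X$. We also require a central edge $e$ separating all $A_a,A_a'$ from all $B_a,B_a'$. No interior edge is then adjacent to two special leaves.

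Let $\ba=(a_0,a_1,\dots)$ be any sequence in $\{1,\dots,m\}$. We perform flips in rounds. Round $j\ge1$ begins and ends at the base tree and has three parts.
\begin{enumerate}
\item[(i)] Flip each interior edge in turn, and flip it back.
\item[(ii)] Flip the stem of $A_{a_{j-1}}$ back and forth some number of times. Then do the same for $B_{a_j}$.
\item[(iii)] Slide $A_{a_{j-1}}$ along the shortest route until it is adjacent to $e$, and do the same with $B_{a_j}$. Flip $e$ so that these two leaves share a vertex. Then undo all the flips of this part in reverse order.
\end{enumerate}
Two special punctures lie on a common pair of pants only in the middle of (iii). Their horoballs are then tangent on a seam, and we call this tangency \emph{contact $j$}. Its \emph{foot} in either chart is the point of $\bc/2\bz$ below the seam.

\begin{Lem}\label{align}
The charts and the numbers in \textup{(ii)} can be chosen so that contact $j$ has foot $p_{j-1}$ in the chart of $A_{a_{j-1}}$ and foot $p_j$ in the chart of $B_{a_j}$, for some sequence $p_j\in2i\bz$. Rounds $1,\dots,j$ depend only on $a_0,\dots,a_j$. After the feet are translated to $0$, the two charts at a contact are related by $J(z)=-1/z$.
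\end{Lem}

\begin{proof}
A sequence of flips followed by its reverse gives a mirror-symmetric union of blocks. It therefore adds an even number of rings to each cusp and returns the seams to their former horizontal positions. The position of a foot on $X$, relative to the start of (iii), depends only on $X$. So all feet on $X$ lie in one coset of $2\bz[i]$, and we translate the chart to make this coset trivial.

Each back-and-forth flip in (ii) raises one special cusp by $2$ and affects no other special cusp. In round $j$, raise $B_{a_j}$ until $p_j$ is higher than the foot that $A_{a_j}$ would have in round $j+1$ if (ii) were omitted there. In round $j+1$, raise $A_{a_j}$ to match.

Finally, the transition between the two charts exchanges $0$ and $\infty$, preserves the plane of the pants and its upper side, and takes $\{r\ge1\}$ to a tangent horoball. Hence it is $J$.
\end{proof}

\subsection{Filling}

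Call the resulting manifold $Y(\ba)$. Fix a small $\eta>0$ and put
$$c_{A_a}=1,\qquad c_{B_a}=1+\eta,\qquad c_{A_a'}=c_{B_a'}=2 .$$

\begin{Def}
A \emph{model} is a complete hyperbolic manifold $Y$ obtained from $Y(\ba)$ by filling finitely many torus cusps along slopes $1/\nu$, together with charts in which the puncture groups are generated by $z\mapsto z+2$. We require that $Y$ has the same funnels as $Y(\ba)$, that it agrees with $Y(\ba)$ above some level, charts included, and that the cusp neighborhoods $C_X=\{r\ge c_X\}/2\bz$ are embedded and pairwise disjoint.
\end{Def}

The manifold $Y(\ba)$ is itself a model. Given a model and a large $j$, let $Y^-$ be the part below the end of round $j$. By Lemma \ref{align} we may change $\ba$ arbitrarily after $a_j$ and rebuild the blocks above $Y^-$. This gives another model.

The \emph{overlap set} of a model consists of the points with a lift lying in two distinct horoballs $\{r\ge0.9\,c_X\}$. Such a point is moved a bounded distance by two parabolics with different fixed points. So it lies a bounded distance from the convex core and, by the Margulis lemma, in a uniformly thick part. Among the blocks, overlaps occur only at contacts. Thus the overlap set consists of a compact set together with small neighborhoods of the later contacts. In particular the horoballs $\{r\ge c_X\}$ are uniformly separated.

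\begin{Lem}\label{fill3}
Let $Y$ be a model, and let $Y_\nu\supset Y$ be its $1/\nu$ filling at one torus cusp. For large $\nu$, $Y_\nu$ is a model. Its metric can be arranged to converge to that of $Y$ on compact sets, and to agree with it above some level and on any given small ball in a funnel away from the $C_X$. The charts can be arranged to agree near each $C_X$. The compact set in the description of the overlap set can be taken independent of $\nu$.
\end{Lem}

\begin{proof}
Choose a level above this cusp and all earlier fillings, high enough that the part $W$ of the convex core below it is connected. Then $W$ has finite volume and is bounded by geodesic thrice-punctured spheres. Apply Theorem \ref{dehn} to the double of $W$, filling symmetrically. The filled halves $W_\nu$ again have geodesic boundary. Thrice-punctured spheres are rigid, so the funnels and the upper blocks can be reattached. The horoballs on which a puncture of the pants has a given length match across the gluing, so the result is complete.

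Normalize the charts to agree with the old ones on the upper blocks. They then converge to the old charts. Since the overlap sets are uniformly thick and close to the convex core, their parts near $W_\nu$ stay in a fixed compact subset of $Y$. It follows that the $C_X$ remain embedded and disjoint. An isotopy, small on compact sets, makes the coordinates agree near the $C_X$ and on the given ball.
\end{proof}

\section{Gluing the Cusps in Dimension $n$}

\subsection{The manifold $\ol Q$}

From now on $n\ge4$. Use coordinates $(z,y,w,t)\in\bc\times\br\times\br^{n-4}\times[0,\infty)$ on $\ol\bh^n$ and put $r=|(y,w,t)|$. The complement of the sphere $\{r=0\}\cup\{\infty\}$ is $\bh^3\times\bd$, where $\bd$ is the closed hemisphere of directions of $(y,w,t)$. The group $PSL_2(\bc)$ acts on the first factor only. So $Y\times\bd$ is a bordered manifold for every model $Y$.

In the charts of $A_a$, $B_a$ and $A_a'$ remove the half-space $\{y>c_X\}$, and in the chart of $B_a'$ remove $\{y<-2\}$. These half-spaces lie over the $C_X$, so they are disjoint. Call their bounding hyperplanes \emph{walls}. Horoballs at distance $\ell$ give walls at distance at least $\cosh^{-1}(2e^\ell-1)$, so the walls are uniformly separated. Put
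$$I(z,y,w,t)=(-\bar z,\,2-y,\,w,\,t),\qquad v_*=-\eta\, e_y .$$
Glue the wall of $A_a$ to that of $B_a$ by $IT_{v_*}$. Glue the wall of $A_a'$ to that of $B_a'$ by $(z,y,w,t)\mapsto(-z,y-4,w,t)$.

Next remove a round half-ball lying over a small ball in a funnel of $Y$, away from the $C_X$. Remove a round half-ball from $\ol N_\Delta$ meeting $\mathcal C$ in a set of measure less than $\varepsilon$, and glue along the two new walls. Finally delete $\Omega_1/\Delta$. Call the resulting bordered manifold $\ol Q$. Its interior is complete because the walls are uniformly separated. We always normalize holonomies to be the inclusion on $\Delta$.

The boundary $\partial\ol Q$ is connected, as is its part lying over $Y^-$ for large $j$. Indeed, $Y$ and $Y^-$ remain connected when the $C_X$ are removed, and $\partial\bd$ is connected for $n\ge5$. When $n=4$, the sheets $y>0$ and $y<0$ are joined by the gluing of $A_a'$ to $B_a'$.

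As a smooth manifold, $\ol Q$ depends only on the smooth manifold $Y$ and its coordinates near the $C_X$ and on the small ball. So the construction also makes sense for the manifold $Y_\infty$ obtained by filling \emph{all} torus cusps of $Y(\ba)$ along slopes of the form $1/\nu$. Denote the interior of the result by $Q_\infty$.

\begin{Lem}\label{topology}
$Q_\infty$ is the interior of $\ol N_\Delta\,\natural\,(S\times D^{n-2})$, where $S$ is the closed orientable surface of genus $2m$.
\end{Lem}

\begin{proof}
We have $Y_\infty\cong S_0\times\br$. After an isotopy we may assume that on each $C_X$ the second coordinate is $\operatorname{Im}z$ and the first is $(\operatorname{Re}z,r)$. Parametrize the interior of $\bd$ by $y/r\in(-1,1)$ and the direction of $(w,t)$. This direction ranges over a copy of $\br^{n-4}$ and is preserved by all the gluings.

Over a glued pair of cusps, the coordinates $(y,|(w,t)|)$ range over an open half-plane with two tangent open half-discs removed. This region is a product $[0,1]\times(-1,1)$. So before $\ol N_\Delta$ is attached, we have an $\br^{n-2}$-bundle over the surface obtained by joining the punctures of $S_0$ in pairs. That surface is orientable, since every gluing reverses $\operatorname{Re}z$.

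The transition function is trivial at the special pairs. At the other pairs it negates the two coordinates $\operatorname{Im}z$ and $y/r$. This is a constant element of $SO(2)$ and can be deformed to the identity, so the bundle is trivial. Attaching $\ol N_\Delta$ is a boundary connected sum.
\end{proof}

\subsection{Shearing}

We now vary the gluing maps. Fix a small $\sigma>0$ and a smooth function $\chi(y)$ equal to $0$ for $y\le1-2\sigma$ and to $1$ for $y\ge1-\sigma$. For $|v|\le\eta$ define $\hat v$ by $T_{\hat v}IT_{v_*}=IT_v$, and let $\Phi_v$ be the shear that adds $\chi(y)\hat v$ to a point. It preserves $t$ and commutes with $T_2$. Its derivative tends uniformly to the identity as $\eta\to0$, and $\Phi_{v_*}$ is the identity.

Let $\bv=(v_1,\dots,v_m)$ with $v_1=v_*$ and all $|v_a|\le\eta$. Let $\rho_\bv$ be the representation of $\pi_1Q$ obtained from the holonomy by replacing $IT_{v_*}$ with $IT_{v_a}$ in the gluing of $A_a$ to $B_a$. On the basic piece of $\wt Q$, apply $\Phi_{v_a}$ in every lift of the chart of $B_a$, and extend $\rho_\bv$-equivariantly. By the definition of $\hat v$ these maps fit together across the walls. We get a local diffeomorphism $D_\bv$ to $\ol\bh^n$, defined except where the support of one shear meets another support or a wall other than its own. This exceptional set lies over the overlap set. If $a_j=1$ for all large $j$, as we now assume, it is compact in $\ol Q$.

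\begin{Def}
A \emph{$\bv$-structure} on $\ol Q$ is an even $\rho_\bv$-equivariant local diffeomorphism $D\colon\wt Q\to\ol\bh^n$ that agrees with $D_\bv$ outside the preimage of a compact set.
\end{Def}

\begin{Lem}\label{dense}
A $\bv$-structure $D$ induces a complete metric on $Q$. The sets $D(\partial\wt Q)$ and $\rho_\bv(\pi_1Q)\Omega_1$ are disjoint, and their union is dense in the sphere.
\end{Lem}

\begin{proof}
First consider the original structure on $\ol Q$. The lifted pieces tile $\bh^n$, which gives disjointness. Since the walls are uniformly separated, every infinite nested sequence of walls shrinks to a point. So an open ball in the sphere either meets the ideal boundary of a wall or lies in the closure of a single piece. In the first case it meets $D(\partial\wt Q)$. In the second case it meets the stated union, because only a $2$-sphere or a translate of $\Lambda_\Delta$ has been omitted from that closure.

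In general, the metric of $D$ is bi-Lipschitz to the original one. This holds outside a compact subset of $\ol Q$ because the shears are bi-Lipschitz, and on a compact subset it holds for any two bordered structures. The two developing maps therefore differ by an equivariant homeomorphism of $\ol\bh^n$, which is the identity on $\Omega_1$.
\end{proof}

\subsection{The necklace}\label{necklace}

Consider contacts far above all fillings. Let $o=(0,1,0,0)$. Let $\theta\in G$ be inversion in the unit sphere about $o$, followed by a Euclidean isometry preserving $t$ and taking $o$ to $0$ and $-e_y$ to $e_1$. Write the new coordinates as $x=(x_1,x_\perp)$, with $t$ included in $x_\perp$. The \emph{frame} of contact $j$ is obtained from the chart of $A_{a_{j-1}}$ by translating $p_{j-1}$ to $0$ and applying $\theta$.

The map $JI$ is reflection in $\{y=1\}$ followed by inversion in the unit sphere. Under $\theta$ these mirrors become $\{x_1=0\}$ and $\{x_1=\frac12\}$, so $\theta JI\theta^{-1}$ is the unit translation $\tau=T_{e_1}$. Set
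$$h(v)=\theta JIT_v\theta^{-1}=\tau\,u(v),\qquad u(v)=\theta T_v\theta^{-1},\qquad h_*=h(v_*).$$
The $u(v)$ form the unipotent subgroup fixing $0$. Since $I$ commutes with translation by $p_j\in i\br$, Lemma \ref{align} gives the key fact:
\begin{equation}\label{eq:step}
\text{\emph{under $\rho_\bv$, the transition from frame $j+1$ to frame $j$ is $h(v_{a_j})$.}}
\end{equation}
In the original structure the transition is always $h_*$.

In a frame, the two walls at the contact bound the region $V_0=\{x_1\ge0\}\cap h_*\{x_1\le0\}$. The set $\{|x|\ge100\}$ is the half-ball of radius $1/100$ about $o$. These half-balls lie over small neighborhoods of the tangency points. So they embed disjointly in $Y\times\bd$ and meet no other wall, and no shear support except the one belonging to the second wall. Put $R=101$. We take $\sigma$ so small that, within $\{|x|\le4R\}$, this support lies in $\{x_1>\frac12\}$.

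On the slab $\{0\le x_1\le1,\ |x_\perp|\le3R\}$, use a fixed cutoff in $x_1$ to interpolate from the identity near $x_1=0$ to $h_*\tau^{-1}$ near $x_1=1$. For small $\eta$ this is an embedding $\psi_*$ of the slab into $V_0$. The image of $\{|x_\perp|\le R\}$ contains $V_0\cap\{|x|\le100\}$.

Writing $\Phi_v$ in the frame, put $\psi_v=\Phi_v\psi_*$ on $\{|x_\perp|\ge R/2\}$. This map is the identity near $x_1=0$ and equals $h(v)\tau^{-1}$ near $x_1=1$. Extend it over the rest of the slab by cutoffs, keeping these two properties, with $\psi_{v_*}=\psi_*$. As $\eta\to0$, all $\psi_v$ tend to the identity in $C^1$.

On the axis, $h_*(x_1)=1+x_1/(1+\eta x_1)$. Thus $h_*$ is a hyperbolic element without rotation, with fixed points $\frac12\pm(\frac14+\frac1\eta)^{1/2}$. Let $\ol V=\{x_1\ge0\}\cup\{\infty\}$. The regions $h_*^kV_0$, $k\ge0$, tile $\ol V$ minus the attracting point. Let $T\subset\ol V$ be the closure of
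$$\bigcup_{k\ge0}h_*^k\psi_*(\{|x_\perp|\le R\}),$$
and fix an integer $\lambda>\eta^{-1/2}+3$. Since $h_*$ preserves each circular arc joining its fixed points, for small $\eta$ we have
\begin{equation}\label{eq:tail}
T\subset\{0\le x_1<\lambda-1,\ |x_\perp|<2R\}.
\end{equation}

Given a word $\omega=(v^0,\dots,v^{q-1})$, put $f_0=1$ and $f_{k+1}=f_kh(v^k)$. Let
$$Z=\{0\le x_1\le q+\lambda,\ |x_\perp|\le3R\},\qquad Z'=\{0\le x_1<q+\lambda-1,\ |x_\perp|<2R\}.$$
Define a smooth immersion of $Z$ by
$$\Psi_\omega=\begin{cases}f_k\psi_{v^k}\tau^{-k}&\text{on }k\le x_1\le k+1,\quad k<q,\\ f_q\tau^{-q}&\text{on }x_1\ge q.\end{cases}$$
Write $\Psi_*$ for the map of the constant word $(v_*,\dots,v_*)$ of length $q$. It is an embedding into $\ol V$. By \eqref{eq:tail}, the set $U=\Psi_*(Z')$ is a neighborhood of $T$ in $\ol V$.

\begin{Lem}\label{tube}
Suppose that contact $j$ is far above all fillings and that $a_k=1$ for $k>j+q$. Let $\omega=(v_{a_{j+1}},\dots,v_{a_{j+q}})$. The frame of contact $j+1$ extends to an embedding of $\ol V\setminus T$ in $\ol Q$. The exceptional points of $D_\bv$ at contacts after $j$ lie in $\ol V\setminus U$. On $U\setminus T$ the map $D_\bv$, written in this frame, is $\Psi_\omega\Psi_*^{-1}$.
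\end{Lem}

\begin{proof}
In the frame of contact $j+1+k$, the part of $\ol V\setminus T$ in $h_*^kV_0$ lies in $\{|x|\ge100\}$. This gives the embedding. Exceptional points occur only for $k<q$, on the first wall and with $|x|>4R$, hence outside $U$. By \eqref{eq:step}, on the $k^{th}$ region $D_\bv$ equals $f_k\Phi_{v^k}h_*^{-k}$ if $k<q$, and equals $f_qh_*^{-q}$ if $k\ge q$. Off $T$ these are the formulas for $\Psi_\omega\Psi_*^{-1}$.
\end{proof}

\section{Steering}

\subsection{Following a sequence of frames}

The first lemma says that finitely many joints suffice to follow any slowly varying path. Its first step is the standard accessibility argument of control theory (see \cite{js}).

\begin{Lem}\label{steer}
Let $\mathcal U$ be a neighborhood of $1$ in $G$ and let $\eta>0$. There are a finite set $\mathcal E$ of vectors of length at most $\eta$ and a neighborhood $\mathcal V$ of $1$ with the following property. If $s_0=1,s_1,\dots\in G$ satisfy $s_k^{-1}s_{k+1}\in\tau\mathcal V$, then there are $v^k\in\mathcal E$ such that $f_k=h(v^0)\cdots h(v^{k-1})$ lies in $s_k\,\mathcal U$ for all $k$.
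\end{Lem}

\begin{proof}
Put $\Pi_l(v^1,\dots,v^l)=\tau^{-l}h(v^1)\cdots h(v^l)$, and let $\mathfrak n$ be the Lie algebra of $\{u(v)\}$. We claim that, for some $l$, the map $\Pi_l$ takes every neighborhood of $0$ onto a neighborhood of $1$.

Choose $l_0$ and a point at which the rank of $\Pi_{l_0}$ is maximal among all lengths and all points. Near that point the image is a submanifold of $G$. Appending two more factors does not raise the rank, so the left-invariant fields from $\Ad(\tau)\mathfrak n$ and $\Ad(\tau^2)\mathfrak n$ are tangent to this submanifold. These are the unipotent algebras at two distinct points, and they generate the Lie algebra of $G$. Hence the rank is $\dim G$. By analyticity, $\Pi_{l_0}$ has regular points arbitrarily near $0$.

Let $G_1\cong SO(n-2)$ be the group of rotations about the $x_1$-axis. The algebra $\mathfrak n$ consists of the vector fields $|x|^2b-2\langle b,x\rangle x$ on $\br^{n-1}$. Replacing $x$ by $x+ke_1$ gives a quadratic polynomial in $k$ with coefficients
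$$|x|^2b-2\langle b,x\rangle x,\qquad 2\big(x_1b-b_1x-\langle b,x\rangle e_1\big),\qquad b-2b_1e_1 .$$
As $b$ varies these span $\mathfrak n$, the dilations, the rotations in planes containing $e_1$, and the translations. So $\Pi_3$ followed by $G\to G/G_1$ is a local diffeomorphism at $0$.

We can therefore extend a small regular point of $\Pi_{l_0}$ by three small vectors to obtain a regular point of $\Pi_{l_0+3}$ with value $g\in G_1$. Some element of $O(n-2)$ conjugates $g$ to $g^{-1}$. It commutes with $\tau$ and acts isometrically on the parameter of $u$. Thus $g^{-1}$ is also the value of a small word. Concatenating the two words gives a small regular point of $\Pi_{2l_0+6}$ with value $1$, which proves the claim.

Now fix $\beta\le\eta$ and a compact neighborhood $\mathcal O$ of $1$ such that $\mathcal O^{-1}$ consists of values of $\Pi_l$ on vectors shorter than $\beta$. Choose $\mathcal V$ and an open neighborhood $\mathcal W$ of $1$ so small that always $s_{k+l}^{-1}s_k\mathcal W\tau^l\subset\mathcal O$. By compactness there is a finite set $\mathcal E$ of vectors shorter than $\beta$ such that each $g\in\mathcal O$ satisfies $g\,\Pi_l(\omega)\in\mathcal W$ for some $\omega\in\mathcal E^l$. If $f_k\in s_k\mathcal W$, we can then choose the next $l$ vectors so that
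$$s_{k+l}^{-1}f_{k+l}=(s_{k+l}^{-1}f_k\tau^l)\,\Pi_l(\omega)\in\mathcal W .$$
Continue inductively. As $l$ is fixed, the intermediate errors lie in $\mathcal U$ provided that $\beta$, $\mathcal W$ and $\mathcal V$ were small enough.
\end{proof}

\subsection{Making a map conformal along an arc}

\begin{Lem}\label{straighten}
Let $f$ be an even orientation-preserving diffeomorphism of bordered manifolds with dilatation less than $H$, and let $c$ be a compact embedded smooth arc in the boundary. We can change $f$ in an arbitrarily small neighborhood of $c$, without changing it on $c$, so that its derivative is conformal at each point of $c$ and its dilatation is still less than $H$. No change is needed near points of $c$ around which $f$ is already conformal.
\end{Lem}

\begin{proof}
Extend $c$ slightly. Develop neighborhoods of $c$ and $f(c)$ into the upper half-space so that the arcs avoid $\infty$. Along $c$ write the polar decomposition $df=OP$. For $0\le s\le1$ set
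$$L_s=\mu_s\,O\,R_s\,P^s .$$
Here $R_s$ is the shortest rotation taking the direction of $P^sc'$ to that of $Pc'$, and $\mu_s>0$ is chosen so that $L_sc'=df(c')$. The rotation is well defined and smooth because $\langle P^sc',Pc'\rangle>0$. Then $L_1=df$, the map $L_0$ is conformal, and $L_s$ has dilatation at most that of $df$. Also $L_s$ commutes with $t\mapsto-t$, and $L_s=df$ wherever $df$ is conformal.

For a small vector $\xi$ normal to $c$ at $p$, replace $f(p+\xi)$ by
$$f(p+\xi)+\big(L_{s(p,\xi)}(p)-L_1(p)\big)\xi .$$
We take $s=0$ near the original arc, and $s=1$ outside a thin tube and near the ends of the extended arc. A slowly varying cutoff in $\log|\xi|$ makes $|\xi|\,|\nabla s|$ as small as we like. The new derivative is then arbitrarily close to $L_{s(p,\xi)}(p)$, and equals $L_0$ on $c$. The new map is a proper local diffeomorphism of degree one, hence a diffeomorphism.
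\end{proof}

\section{Eliminating the Conformal Boundary}

\subsection{Choice of constants}

Given $H>1$, fix $\delta>0$ small in terms of $H$ and $n$. Below, \emph{close} means within $O(\delta)$ in $C^1$, with a constant depending only on $n$.

Choose $\eta$ as in \S\ref{necklace}, and so small that all $\psi_v$ and $\Phi_v$ are close to the identity. This fixes $\lambda$. Choose $\mathcal U$ so that its elements are close to the identity on the ball $\{|x|\le\lambda+100R\}$, and apply Lemma \ref{steer}. Shrink $\mathcal V$ so that its hypothesis forces $s_k^{-1}s_{k+l}$ to be close to $\tau^l$ on this ball whenever $|l|\le\lambda+100R$. Enlarge $\mathcal E$, if necessary, to contain two vectors with different $z$-components.

Let $m=|\mathcal E|^2+1$. Choose $\bv,\bv'$ so that $(v_1,v_1')=(v_*,v_*)$ and the remaining pairs $(v_a,v_a')$ run through $\mathcal E\times\mathcal E$. One sequence $\ba$ can then encode two unrelated words in $\mathcal E$. Note that $m$, and hence $S$, depends only on $n$ and $H$.

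\begin{Def}
A \emph{state} is a model with $a_j=1$ for large $j$, together with a $\bv$-structure $D$ and a $\bv'$-structure $D'$ on $\ol Q$ between which the identity has dilatation less than $H$.
\end{Def}

For $Y(1,1,1,\dots)$ the exceptional sets are empty, so $D_\bv$ and $D_{\bv'}$ form an initial state. We describe two ways to pass from one state to another.

\subsection{Filling a cusp}

\begin{Prop}\label{fill}
Given a state and a torus cusp of its model, the fillings $Y_\nu$ carry states for large $\nu$. Their structures converge to the given ones on compact subsets of $\ol Q$, and their holonomies converge.
\end{Prop}

\begin{proof}
Lemma \ref{fill3} gives inclusions $\ol Q\subset\ol Q_\nu$ along which the bordered structures and the representations $\rho_\bv$, $\rho_{\bv'}$ converge. All the exceptional sets lie in one compact set $C\subset\ol Q$. Enlarge $C$ so that $D=D_\bv$ and $D'=D_{\bv'}$ outside it. Off $C$, the sheared developing maps of $\ol Q_\nu$ converge to $D$ and $D'$, and we apply Theorem \ref{holonomy}.

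The resulting maps are local diffeomorphisms for large $\nu$. They are invariant under the kernel of $\pi_1Q\to\pi_1Q_\nu$, and they extend over the filled region as the sheared developing maps. On the compact set $C'$ the dilatation bound persists by convergence. Outside $C'$ it holds because the shears are close to the identity.
\end{proof}

\subsection{Rerouting the necklace}

Call a point of the sphere a \emph{marked cusp point} if it is the fixed point of $\rho_\bv(\gamma)$ for some $\gamma\in\pi_1Q$ conjugate to a loop around a special puncture.

\begin{Prop}\label{reroute}
Given a state, let $B$ be an open ball meeting $D(\partial\wt Q)$. Let $C\subset Q$ and $K\subset D(\partial\wt Q)$ be compact. For every large $j$ we can change $\ba$ after $a_j$ and find a new state such that:
\begin{enumerate}
\item both structures are unchanged near $C$, and the holonomies of loops over $Y^-$ are unchanged;
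\item $B$ contains a marked cusp point;
\item the new set $D(\partial\wt Q)$ contains $K$, apart from a subset of arbitrarily small measure.
\end{enumerate}
\end{Prop}

\begin{proof}
Choose $\tilde\zeta\in\partial\wt Q$ with $D(\tilde\zeta)\in B$, and let $\zeta$ be its projection. Let $\ol Q{}^-$ be the part of $\ol Q$ over $Y^-$, including the summand $\ol N_\Delta$. Take $j$ so large that $a_k=1$ for $k\ge j$ and that $\ol Q{}^-$ contains, away from its frontier, the following: the set $C$, the compact set outside which $(D,D')=(D_\bv,D_{\bv'})$, and the projection of a compact connected set containing the base point, $\tilde\zeta$ and $D^{-1}(K)$.

\emph{Step 1: the arc.} Form $\ol A$ by gluing the whole half-space $\ol V$, in the frame of contact $j+1$, to $\ol Q{}^-$ along $\{x_1=0,\ |x|>R\}\cup\{\infty\}$. The \emph{frontier} of $\ol A$ consists of the rest of the frontier of $\ol Q{}^-$ and the disc $\{x_1=0,\ |x|\le R\}\subset\ol V$. Both $D$ and $D'$ extend to $\ol A$ by the standard structure on $\ol V$.

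Fix $\kappa>0$ small in terms of $\mathcal V$ and $R$. Choose an embedded arc $c$ in the ideal boundary of $\ol A$ that begins with the segment $[0,2/\kappa]$ of the $x_1$-axis and later passes through $\zeta$. After this segment it should avoid the frontier and the half-ball $\{|x|<2/\kappa\}\subset\ol V$. Such an arc exists because the ideal boundary of $\ol Q{}^-$ is connected and has dimension at least three. Develop both structures along $c$, starting with the identity on $\ol V$. By general position both developed arcs avoid $\infty$.

Apply Lemma \ref{straighten} to the identity from $(\ol A,D)$ to $(\ol A,D')$. We get a map $F_1$ of dilatation less than $H$ that is the identity on $\ol V$ and has conformal derivative along $c$.

\emph{Step 2: two tubes.} For small $r_0>0$ put $\varrho_k=\max\{(1-\kappa)^k,r_0\}$. Place points $c_0=0,c_1,\dots$ along the first developed arc, with arclength $\varrho_k$ between $c_k$ and $c_{k+1}$. The spacing has dropped to $r_0$ by the middle of the initial segment. Let $c_q$ be the point nearest to $\zeta$ along the arc.

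Choose similarities $s_k\in G$ with $s_0=1$, $s_k(0)=c_k$ and $s_k(e_1)=c_{k+1}$, turning as little as possible at each step. Let $s_k'$ be $s_k$ followed by the affine approximation to $F_1$ at $c_k$; it is again a similarity. As $r_0\to0$, the maps $(s_k')^{-1}F_1s_k$ tend to the identity in $C^1$ on bounded sets, uniformly in $k$. For small $r_0$ both sequences therefore satisfy the hypothesis of Lemma \ref{steer}. That lemma gives words $\omega,\omega'\in\mathcal E^q$ following them.

By our choice of constants, $s_k^{-1}\Psi_\omega\tau^k$ is close to the identity on $\tau^{-k}Z\cap\{|x_1|\le50R\}$. In particular it is injective on this convex set. Slabs whose indices differ by more than $40R$ have disjoint images in $\ol A$. On the initial segment this holds because $\kappa$ is small, and elsewhere because $c$ is embedded and $r_0$ is small. So $\Psi_\omega$ defines an embedding $\Psi\colon Z\to(\ol A,D)$. Likewise $\Psi_{\omega'}$ defines an embedding $\Psi'\colon Z\to(\ol A,D')$.

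\emph{Step 3: matching the tubes.} The map $(\Psi')^{-1}F_1\Psi$ is defined on the part of $Z$ within distance $\frac12$ of $Z'$. It is close to the identity, and equal to it near $x_1=0$. Use a cutoff to make it the identity on $Z'$. This changes $F_1$, inside $\Psi(Z)$ only, to a diffeomorphism $F$ with
$$F\Psi=\Psi'\quad\text{on }Z'.$$
Where it was changed, $F$ has dilatation $1+O(\delta)$. So its dilatation is less than $H$ everywhere.

The embeddings $\Psi_*$ and $\Psi$ of $Z$ agree near $x_1=0$. Compressing $Z$ toward that face shows that they are isotopic. By isotopy extension there is a diffeomorphism $\vp$ of $\ol A$ with $\vp\Psi_*=\Psi$. Both $\vp$ and $F$ are isotopic to the identity through maps that are the identity near the frontier. These isotopies are supported in the union of $\ol V$ and a neighborhood of $c$, which we can make arbitrarily thin.

\emph{Step 4: the new state.} Choose $a_{j+1},\dots,a_{j+q}$ to encode the pair of words $(\omega,\omega')$, and put $a_k=1$ for $k>j+q$. Let $\ol Q{}^+$ be the part of the new manifold lying above $Y^-$. By Lemma \ref{tube}, the new manifold is the union of
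$$\ol A\setminus T\qquad\text{and}\qquad\ol Q{}^+\setminus(\ol V\setminus U),$$
which meet in $U\setminus T$ and along the frontier of $\ol A$.

On the first set use the structures $D\circ\vp$ and $D'\circ F\vp$. On the second use $D_\bv$ and $D_{\bv'}$. They agree along the frontier. They also agree on $U\setminus T$, where by Lemma \ref{tube} they are $\Psi_\omega\Psi_*^{-1}$ and $\Psi_{\omega'}\Psi_*^{-1}$. The set $\ol V\setminus U$ is compact, and $\vp$ and $F$ are isotopic to the identity relative to the frontier. So the resulting developing maps equal $D_\bv$ and $D_{\bv'}$ outside the preimage of a compact set. Between the two structures, the identity has the dilatation of $F$ on the first set and that of the shears on the second. Thus we have a state.

It remains to check the three properties. As $c$ lies in the ideal boundary, a thin neighborhood of it misses $C$, which gives (1). By \eqref{eq:step} the point $\Psi(qe_1)$, which is the origin of a frame, develops along any path from the base point in $\ol A$ to a marked cusp point. It tends to $\zeta$ as $r_0\to0$. Developing along the path that defines $\tilde\zeta$ gives (2). Finally, a boundary point of $\ol Q{}^-$ outside $\Psi(Z)$ lies in $\vp(\ol A\setminus T)$, so it survives with the same developed image. The part of $\Psi(Z)$ in $\ol Q{}^-$ shrinks to a subset of $c$ as $r_0\to0$, which gives (3).
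\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Let $B_1,B_2,\dots$ be a basis of open balls for the sphere. Let $W\subset\Omega_0$ be a relatively compact measurable fundamental set for $\Delta$, with the probability measure lifted from $\mathcal C$. In the initial state,
\begin{equation}\label{eq:measure}
D(\partial\wt Q)\text{ contains a compact subset of $W$ of measure greater than }1-\varepsilon.
\end{equation}

At step $k$ we first deal with $B_k$. By Lemma \ref{dense}, it meets $\rho_\bv(\pi_1Q)\Omega_1$ or $D(\partial\wt Q)$. In the first case it contains a point $\rho_\bv(\gamma_k)\xi_k$ with $\xi_k\in\Omega_1$. In the second case we apply Proposition \ref{reroute} with $j\ge k$, after which it contains a marked cusp point, fixed by some $\rho_\bv(\gamma_k)$. In either case call this point the $k^{th}$ \emph{witness}. We then fill the lowest remaining torus cusp by Proposition \ref{fill}. Both operations can be made to preserve \eqref{eq:measure}.

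At the end of step $k$ choose a compact set $C_k\subset Q$ containing $C_{k-1}$, a loop representing $\gamma_k$, and the closed balls of radius $k$ about the base point in both metrics. We require later reroutings to leave $C_k$ untouched. We take later filling coefficients so large that on $C_k$ the developing maps converge smoothly and the metrics change by a total factor of at most $2$. We also require each witness to stay in a fixed compact subset of its ball. At each step these are finitely many conditions.

Each term of $\ba$ eventually stabilizes, and every torus cusp is eventually filled. Choosing the $C_k$ large enough, we may assume that they exhaust the resulting manifold $Q_\infty$. By Lemma \ref{topology}, $Q_\infty=N$. In the limit we obtain two hyperbolic metrics on $N$. They are complete, since a path from the base point that leaves $C_k$ has length at least $k/2$. The identity has dilatation at most $H$. The holonomies $\rho,\rho'$ are the limits of $\rho_\bv,\rho_{\bv'}$ on each loop.

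For (1), note that at each step $\Omega_1$ is disjoint from the limit set. Fixed points of loxodromic elements of $\Gamma$ are limits of loxodromic fixed points at finite steps, so $\Omega_1\subset\Omega_\Gamma$. The frontier of $\Omega_1$ lies in $\Lambda_\Delta\subset\Lambda_\Gamma$. Hence $\Gamma\Omega_1$ is a union of components of $\Omega_\Gamma$. The limit of the $k^{th}$ witness lies in $B_k$, and it is either a parabolic fixed point of $\Gamma$ or a point of $\Gamma\Omega_1$. So every open ball meets $\Lambda_\Gamma\cup\Gamma\Omega_1$, and $\Omega_\Gamma$ has no other components.

For (2), take a finite set $E\subset\pi_1N$. By \eqref{eq:measure} and Lemma \ref{dense}, at each late step $W\cap\rho_\bv(E)\Omega_1$ has measure less than $\varepsilon$. Since $\Omega_1$ is open, Fatou's lemma shows that $W\cap\rho(E)\Omega_1$ has measure at most $\varepsilon$. Now let $E$ exhaust $\pi_1N$ and use (1).

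For (3), the maps $D'D^{-1}$ at the finite steps are uniformly quasiconformal and converge on compact subsets of $\bh^n$. They therefore converge on $\ol\bh^n$. Each is the identity on $\Omega_1$, so the limit is too. By equivariance and (1), it is conformal on $\Omega_\Gamma$.

For (4), observe that $\rho$ and $\rho'$ agree on $\pi_1Y_\infty$, which acts in a copy of $PSL_2(\bc)$. The initial model has four parabolic fixed points that do not lie on a circle, and we may take the fillings so long that this persists in the limit. An isometry conjugating $\rho$ to $\rho'$ fixes these four points. It thus fixes the Riemann sphere pointwise and preserves the coordinate $z$ in each limiting chart. It must also intertwine the gluing maps $IT_{v_a}$ and $IT_{v_a'}$ for every $a$. This is impossible when $v_a$ and $v_a'$ have different $z$-components, as they do for some $a$.
\end{proof}

\section{Basmajian's Identity and Rigidity}

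\begin{proof}[Proof of Theorem \ref{basfail} and Corollary \ref{ahlfors}]
Let $\Delta=\pi_1\Sigma$ act on a hyperplane of $\bh^n$. Then $\Omega_\Delta$ consists of two round balls $\Omega_0$ and $\Omega_1$. Identify $\mathcal C=\Omega_0/\Delta$ with $\Sigma$ by sending a point of $\Sigma$ to the endpoint of its normal geodesic, and give $\mathcal C$ the normalized volume of $\Sigma$. Apply Theorem \ref{main}.

By (1), $\Omega_\Gamma$ is a disjoint union of round balls, namely the translates of $\Omega_1$. The stabilizer of $\Omega_1$ contains the cocompact group $\Delta$ with finite index. It equals $\Delta$, because $\Delta$ is a free factor of $\Gamma$. The convex hull of $\Lambda_\Gamma$ is the complement of the open half-spaces bounded by these balls. So the convex core $M$ has totally geodesic boundary $\Sigma$. It is $N$ with a collar of one end removed, and hence is tame.

The normal geodesic from $x\in\Sigma$ returns to $\partial M$ exactly when its lift ends in $\Omega_\Gamma$. By (2) this has probability at most $\varepsilon$, and \eqref{eq:spots} gives the theorem. For $\varepsilon<1$ the limit set has positive measure. It is nowhere dense since $\Omega_\Gamma\neq\emptyset$, which gives the corollary.
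\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Apply Theorem \ref{main} with $\Delta$ trivial. Then $\ol N_\Delta$ is a ball, $N=S\times\br^{n-2}$, and $\Omega_1=\emptyset$. By (1) the first limit set is the whole sphere, and by (3) so is the second. The remaining assertions are (3) and (4).
\end{proof}

\noindent
{\bf Remark.}
By (3) and (4), the groups in Theorem \ref{basfail} also violate the conclusion of Theorem \ref{sullivan}. Their limit sets are Schottky sets admitting a non-M\"obius quasiconformal map to another Schottky set. By \cite{bkm} this can only happen for Schottky sets of positive measure. So for manifolds that equal their convex core and have totally geodesic boundary, a failure of quasiconformal rigidity forces a limit set of positive measure.

\end{document}
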